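\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}

\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\GCH}{\mathsf{GCH}}
\newcommand{\Uf}{\mathcal{U}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\restr}{{\upharpoonright}}
\newcommand{\concat}{{}^\frown}
\DeclareMathOperator{\pcf}{pcf}

\title[Social welfare functions and chromatic incompactness]%
    {Social welfare functions, ultrafilters, \\
     and incompactness of the chromatic number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
    This paper addresses
    a problem of Erd\H{o}s and Hajnal on infinite graphs. We prove in $\ZFC$
    that there is a graph with $2^{\beth_\omega}$ vertices and chromatic number
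    $\aleph_1$ in which every subgraph with at most $\beth_\omega$ vertices is
    countably chromatic. Compactness at this cardinal would supply social
    welfare functions for certain infinite societies, and we use these in place
    of countably complete ultrafilters to refute it. We then show that if
    $\aleph_\omega$ is a strong limit, and in particular under $\GCH$, such a
    graph exists on exactly $\aleph_{\omega+1}$ vertices. Finally we show that
    compactness fails all the way up to the least $\omega$-Erd\H{o}s cardinal,
    if there is one.
\end{abstract}

\maketitle


\section{Introduction}
\label{sec:intro}

The de Bruijn--Erd\H{o}s theorem \cite{deBruijnErdos1951} is the basic
compactness principle of infinite graph theory. For finite $k$, it says that a
graph is $k$-colourable as soon as all of its finite subgraphs are. The usual
proof merges the colourings of the finite subgraphs by means of an ultrafilter.
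The same proof works for countably many colours if the ultrafilter is countably
complete. So if $\kappa$ is strongly compact, a graph is countably chromatic
whenever all of its subgraphs with fewer than $\kappa$ vertices are.

It is much less clear how far this principle must fail among small cardinals.
The classical counterexamples are the shift graphs of Erd\H{o}s and Hajnal
\cite{ErdosHajnal1968}.

\begin{thm}[Erd\H{o}s--Hajnal theorem]
    \label{thm:EH}
    For each $n < \omega$ there is an uncountably chromatic graph with
    $\beth_n^+$ vertices in which every subgraph with at most $\beth_n$ vertices
    is countably chromatic.
\end{thm}

Under the generalised continuum hypothesis ($\GCH$) these graphs have
$\aleph_{n+1}$ vertices. Erd\H{o}s and Hajnal asked in 1968 whether the pattern
continues past $\aleph_\omega$.%
\footnote{%
This is the second question in problem~918 of Bloom's collection \cite{Bloom}.
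}

\begin{prob}[Erd\H{o}s--Hajnal]
    \label{prob:EH}
    Is there a graph with $\aleph_{\omega+1}$ vertices and chromatic number
    $\aleph_1$ in which every subgraph with at most $\aleph_\omega$ vertices is
    countably chromatic?
\end{prob}

Uncountably chromatic graphs of this kind have been obtained from additional
combinatorial hypotheses. Shelah constructed them first in the constructible
universe \cite{Shelah1990}, and later from non-reflecting stationary sets and
almost free families \cite{Shelah2013}. Lambie-Hanson and Rinot
\cite{LambieHansonRinot2019} obtained them from $\GCH$ and a square principle.
If large cardinals are consistent, none of these hypotheses follows from $\GCH$.
In the other direction, Shelah proved that the analogous question for
uncountably many colours can have a negative answer \cite{Shelah1990}.

\begin{thm}[Shelah's compactness theorem]
    \label{thm:Shelah}
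    Relative to large cardinals, the following is consistent with $\GCH$. For
    $1 \leq n < \omega$, a graph with $\aleph_{\omega+1}$ vertices is
    $\aleph_n$-colourable whenever all of its subgraphs with at most
    $\aleph_\omega$ vertices are.
\end{thm}

The case $n = 0$ is recorded as open in \cite{LambieHansonRinot2019}, and we
know of no later solution.%
\footnote{%
A preprint of Shelah \cite{Shelah1018} announces incompactness below the first
fixed point of the aleph function for every regular number of colours. In that
generality the announcement appears to conflict with theorem~\ref{thm:Shelah},
and we make no use of it. Even for countably many colours it would not give
theorem~\ref{thm:main}, since $\beth_\omega$ may lie above that fixed point.
}
For the related notion of list colouring, Feller and Holy
\cite{FellerHoly2026} have shown that compactness characterises large cardinals.
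With ordinary colourings one cannot prescribe the colour of any vertex, and this
makes it hard to recover an ultrafilter from a colouring.

Our approach has a parallel in social choice theory. Fishburn \cite{Fishburn1970} used
ultrafilters to construct social welfare functions which escape Arrow's theorem
\cite{Arrow1950}. Kirman and Sondermann \cite{KirmanSondermann1972} showed that
conversely, the decisive coalitions of a social welfare function form an
ultrafilter. Eastaugh \cite{Eastaugh2023} turned this correspondence into a
method for measuring the strength of possibility theorems, and we take
from that work the suggestion that a social welfare function on a rich enough
domain can stand in for an ultrafilter \cite[theorem~5.4]{Eastaugh2023}.
Lemma~\ref{lem:decisive} below resembles the result that decisiveness can be
read off from a uniformly chosen test profile, and then spreads to other
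profiles \cite[lemma~4.2]{Eastaugh2023}.

This paper shows that compactness at $\beth_\omega^+$ defeats
itself. We describe societies in which every family of at most $\beth_\omega$
profiles has a social welfare function, for the simple reason that it splits
into countably many families with dictators. A social welfare function is a
colouring of a graph of profiles, so compactness would provide one for all
profiles at once. These functions need not come from ultrafilters.
Nevertheless, they can be iterated as though they were countably complete
ultrafilters, and doing so produces a second graph for which compactness fails.

After the preliminaries in \S\ref{sec:prelims}, we introduce \emph{graded
graphs} in \S\ref{sec:graded} and relate their colourings to finite decisive
coalitions. Our main result is proved in \S\ref{sec:welfare}.

\begin{thm}
    \label{thm:main}
    There is a graph with $2^{\beth_\omega}$ vertices and chromatic number
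    $\aleph_1$ in which every subgraph with at most $\beth_\omega$ vertices is
    countably chromatic.
\end{thm}

No assumption beyond $\ZFC$ is needed. The proof works for any infinite number
$\nu$ of colours with $\nu^{\aleph_0} > \nu$ (theorem~\ref{thm:general}), and
theorem~\ref{thm:Shelah} shows that this condition cannot be dropped. In
\S\ref{sec:EH} we derive the following.

\begin{thm}
    \label{thm:aleph}
    If $\aleph_\omega$ is a strong limit cardinal, then problem~\ref{prob:EH}
    has a positive answer.
\end{thm}

In particular the answer is positive under $\GCH$, and the case $n = 0$ of
theorem~\ref{thm:Shelah} is false. We do not settle problem~\ref{prob:EH} when
$\aleph_\omega$ is not a strong limit, since the graph of
theorem~\ref{thm:main} then has too many vertices. In the presence of a modest
large cardinal, the same test profiles carry incompactness much further.

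\begin{thm}
    \label{thm:Erdos}
    Suppose that $\eta$ is the least $\omega$-Erd\H{o}s cardinal. Then there is
    a graph with $\eta$ vertices and chromatic number $\aleph_1$ in which every
    subgraph with fewer than $\eta$ vertices is countably chromatic.
\end{thm}


\section{Preliminaries}
\label{sec:prelims}

Here we collect what is needed about graphs and cardinals
(\S\ref{sec:graphs}), shift graphs (\S\ref{sec:shift}), and products of
cardinals and indiscernibles (\S\ref{sec:settheory}). Only \S\ref{sec:EH} uses
the last of these. We work in $\ZFC$ throughout.


\subsection{Graphs and cardinals}
\label{sec:graphs}

A \emph{graph} is a set of vertices with a symmetric and irreflexive adjacency
relation. It is \emph{$\nu$-colourable} if there is a map from its vertices to a
set of size at most $\nu$ which gives different values to adjacent vertices. It
is \emph{countably chromatic} if it is $\aleph_0$-colourable. The letter $\nu$
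always denotes an infinite cardinal. If the vertices of a graph are partitioned
into countably many sets, each inducing a $\nu$-colourable subgraph, then the
graph is $\nu$-colourable, because we can give the pieces disjoint palettes.

Let $\beth_0(\nu) = \nu$, let $\beth_{n+1}(\nu) = 2^{\beth_n(\nu)}$, and let
$\beth_\omega(\nu) = \sup_n \beth_n(\nu)$. We omit the argument when
$\nu = \aleph_0$. The cardinal $\lambda = \beth_\omega(\nu)$ is a strong limit of
countable cofinality, so $\lambda^{\aleph_0} = 2^\lambda$. Any set of size at
most $\lambda$ can be partitioned into sets $Q_n$, for $n < \omega$, with
$|Q_n| \leq \beth_n(\nu)$.


\subsection{Shift graphs}
\label{sec:shift}

\begin{dfn}[shift graphs]
    Let $A$ be a set of ordinals and let $n < \omega$. The vertices of $S_n(A)$
    are the strictly increasing $(n+1)$-tuples from $A$. Its edges join
    $(\alpha_0,\dotsc,\alpha_n)$ to $(\alpha_1,\dotsc,\alpha_{n+1})$ whenever
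    $\alpha_0 < \dotsb < \alpha_{n+1}$ are elements of $A$.
\end{dfn}

The next lemma is due to Erd\H{o}s and Hajnal \cite{ErdosHajnal1968}. We include
the short proof.

\begin{lem}
    \label{lem:shift}
    Let $\lambda = \beth_\omega(\nu)$ and let $n < \omega$.
    \begin{enumerate}
        \item If $|A| \leq \beth_n(\nu)$, then $S_n(A)$ is $\nu$-colourable.
        \item If $\theta < \lambda$, then $S_n(\lambda)$ is not
            $\theta$-colourable.
    \end{enumerate}
\end{lem}

\begin{proof}
    For part~1, note that $S_0(A)$ is $\beth_n(\nu)$-colourable. It therefore
    suffices to show, for infinite $\theta$, that if $S_k(A)$ is
    $2^\theta$-colourable then $S_{k+1}(A)$ is $\theta$-colourable. Let $c$
    colour $S_k(A)$ by functions from $\theta$ to $2$. Give
    $(\alpha_0,\dotsc,\alpha_{k+1})$ the colour $(\xi,b)$, where $\xi$ is the
    first place at which $c(\alpha_0,\dotsc,\alpha_k)$ and
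    $c(\alpha_1,\dotsc,\alpha_{k+1})$ differ, and
    $b = c(\alpha_0,\dotsc,\alpha_k)(\xi)$. If
    $(\alpha_1,\dotsc,\alpha_{k+2})$ also had colour $(\xi,b)$, then
    $c(\alpha_1,\dotsc,\alpha_{k+1})(\xi)$ would be both $1-b$ and $b$.

    For part~2 we may take $\theta$ to be infinite. The Erd\H{o}s--Rado theorem
    \cite{ErdosRado1956} says that every colouring of the $(n+1)$-element
    subsets of $\beth_n(\theta)^+$ with $\theta$ colours has a homogeneous set
    of size $\theta^+$. Now $\beth_n(\theta)^+ < \lambda$, and any $n+2$
    elements of a homogeneous set give a monochromatic edge.
\end{proof}


\subsection{Products of cardinals and indiscernibles}
\label{sec:settheory}

We need one consequence of Shelah's pcf theory \cite{Shelah1994}, for which
\cite{AbrahamMagidor2010} is a convenient reference. A function $g$ on $\omega$
\emph{eventually dominates} $f$ if $f(k) < g(k)$ for all but finitely many $k$.

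\begin{thm}[Shelah]
    \label{thm:pcf}
    Suppose that $\aleph_\omega$ is a strong limit and
    $2^{\aleph_\omega} > \aleph_{\omega+1}$. Then there is a strictly increasing
    sequence $\langle \mu_k : k < \omega \rangle$ of uncountable cardinals below
    $\aleph_\omega$ such that any $\aleph_{\omega+1}$ members of
    $\prod_k \mu_k$ are eventually dominated by a single member of that product.
\end{thm}

Indeed, the hypothesis gives
$\max \pcf \{ \aleph_n : 0 < n < \omega \} = 2^{\aleph_\omega} >
\aleph_{\omega+1}$, and the $\mu_k$ can be taken to enumerate the complement of
the generator for $\aleph_{\omega+1}$.

Given a function on the finite subsets of a cardinal, a set $H$ is
\emph{homogeneous} if for each $n$ the function is constant on the $n$-element
subsets of $H$. The \emph{least $\omega$-Erd\H{o}s cardinal}, when it exists, is
the least $\eta$ such that every two-valued function on the finite subsets of
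$\eta$ has an infinite homogeneous set. Silver showed that $\eta$ is strongly
inaccessible, and that infinite homogeneous sets still exist for functions with
fewer than $\eta$ values \cite[\S 7]{Kanamori2003}. The following lemma is also
his \cite{Silver1970}; see also \cite{Shelah1982}.

\begin{lem}
    \label{lem:Silver}
    Let $\lambda$ be an infinite cardinal below the least $\omega$-Erd\H{o}s
    cardinal. There is a two-valued function $h$ on the finite subsets of
    $\lambda$ such that for all $\alpha_0 < \alpha_1 < \dotsb$ in $\lambda$,
    there exists $n \geq 1$ with
    $h\{\alpha_0,\dotsc,\alpha_{n-1}\} \neq h\{\alpha_1,\dotsc,\alpha_n\}$.
\end{lem}

\begin{proof}
    Let $f$ be a two-valued function on the finite subsets of $\lambda$ with no
    infinite homogeneous set. Expand $(\lambda,<)$ by one predicate for each
    arity of $f$. List all the formulas of this structure as
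    $\varphi_1,\varphi_2,\dotsc$, so that the free variables of $\varphi_n$ are
    among $x_0,\dotsc,x_{n-1}$. Let $h$ send an $n$-element set to the truth
    value of $\varphi_n$ at its increasing enumeration, and let
    $h(\emptyset) = 0$.

    Suppose the conclusion fails for $\langle \alpha_n : n < \omega \rangle$.
    The structure has definable Skolem functions, so
    $\alpha_n \mapsto \alpha_{n+1}$ extends to an elementary embedding $j$ of
    the Skolem hull $N$ of the sequence into itself. Let $\gamma_0$ be the least
    element moved by $j$, and let $\gamma_{n+1} = j(\gamma_n)$. This sequence is
    strictly increasing. For every formula $\varphi$ and every $l$, the
    statement
    \begin{equation*}
        (\forall \bar{y} < \gamma_p)
        \bigl( \varphi(\bar{y},\gamma_p,\dotsc,\gamma_{p+l}) \leftrightarrow
        \varphi(\bar{y},\gamma_{p+1},\dotsc,\gamma_{p+l+1}) \bigr)
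    \end{equation*}
    holds in $N$ for $p = 0$, since $j$ fixes $\bar{y}$. Applying $j$ gives it
    for all $p$. Hence a final segment of an increasing tuple of $\gamma$'s can
    be moved down one place, whenever there is room, without changing the type
    of the tuple. All increasing tuples of the same length therefore have the
    same type, and $\{ \gamma_n : n < \omega \}$ is homogeneous for $f$. This
    contradicts the choice of $f$.
\end{proof}


\section{Graded graphs and decisive coalitions}
\label{sec:graded}

Our examples arise most naturally with edges of varying strength. A colouring of
such an object is allowed to ignore the edges below some strength, and that
strength may vary from one colour class to another.

\begin{dfn}[graded graphs]
    \label{dfn:graded}
    A \emph{graded graph} is a set $P$ with a decreasing sequence
    $E_0 \supseteq E_1 \supseteq \dotsb$ of symmetric and irreflexive relations.
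    A \emph{$\nu$-colouring} of $Q \subseteq P$ is a pair of functions
    $c : Q \to \nu$ and $m : Q \to \omega$ such that for all $x,y \in Q$,
    \begin{equation*}
        \bigl( c(x) = c(y) \wedge m(x) = m(y) \bigr)
            \rightarrow (x,y) \notin E_{m(x)}.
    \end{equation*}
    We say that $Q$ is \emph{$\nu$-colourable} if it has a $\nu$-colouring.
\end{dfn}

Any set of size at most $\nu$ can serve as the range of $c$. An ordinary graph
is regarded as a graded graph in which every $E_m$ is the adjacency relation,
and the two notions of $\nu$-colourability then agree. A disjoint union of
countably many graded graphs is $\nu$-colourable if and only if each of them is.

For the rest of this section suppose that $\nu^{\aleph_0} > \nu$, and fix a set
$R$ of exactly $\nu^+$ functions from $\omega$ to $\nu$. For distinct
$r,s \in R$, let $\Delta(r,s)$ be the least $n$ such that $r(n) \neq s(n)$.

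\begin{dfn}[test graphs]
    \label{dfn:test}
    Let $Q$ be a subset of a graded graph. The \emph{test graph} $T(Q)$ has
    vertex set $Q \times R$. Two vertices $(x,r)$ and $(y,s)$ are adjacent if
    $r \neq s$ and $(x,y) \in E_{\Delta(r,s)}$.
\end{dfn}

To see the connection with social choice, think of $\omega$ as an electorate and
of the vertices of $T(Q)$ as profiles. Voter $n$ tells $(x,r)$ apart from
$(y,s)$ if either $r \restr n \neq s \restr n$ or $(x,y) \in E_n$. When
$r \neq s$, the two profiles are adjacent exactly when every voter tells them
apart, and a colouring must then give them different outcomes. The next lemma
shows that a finite coalition $\{0,\dotsc,m\}$ is always decisive for this
purpose. One pair of test profiles identifies the coalition, and its
decisiveness spreads to all the points with the same test results.%
\footnote{%
Shelah \cite{Shelah2013} earlier converted non-free families of sequences into
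graphs of large chromatic number. The construction here is different, and it has
the advantage that it does not increase the number of vertices.
}

\begin{lem}
    \label{lem:decisive}
    Let $Q$ be a subset of a graded graph. The following conditions are
    equivalent.
    \begin{enumerate}
        \item $Q$ is $\nu$-colourable.
        \item $T(Q)$ is $\nu$-colourable.
    \end{enumerate}
\end{lem}

\begin{proof}
    We first show that 1 implies 2. Given a $\nu$-colouring $(c,m)$ of $Q$, give
    $(x,r)$ the colour $(c(x), m(x), r \restr m(x))$. There are at most $\nu$
    such colours. If $(x,r)$ and $(y,s)$ were adjacent and had the same colour,
    then $\Delta(r,s) \geq m(x)$, and so
    $(x,y) \in E_{\Delta(r,s)} \subseteq E_{m(x)}$. This contradicts the choice
    of $(c,m)$.

    Now we show that 2 implies 1. Let $d$ be a $\nu$-colouring of $T(Q)$. Since
    $|R| > \nu$, for each $x \in Q$ we can choose distinct $r_x,s_x \in R$ with
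    $d(x,r_x) = d(x,s_x)$. Let $m(x) = \Delta(r_x,s_x)$ and let
    \begin{equation*}
        c(x) = \bigl( d(x,r_x),\ r_x \restr (m(x)+1),\
            s_x \restr (m(x)+1) \bigr).
    \end{equation*}
    This function has at most $\nu$ values. Suppose that $c(x) = c(y)$ and
    $m(x) = m(y)$. Then $s_y$ agrees with $s_x$ on $\{0,\dotsc,m(x)\}$, so
    $r_x \neq s_y$ and $\Delta(r_x,s_y) = m(x)$. We also have that
    $d(x,r_x) = d(y,r_y) = d(y,s_y)$. The vertices $(x,r_x)$ and $(y,s_y)$ are
    therefore not adjacent, which means that $(x,y) \notin E_{m(x)}$.
\end{proof}

\begin{lem}
    \label{lem:transfer}
    Let $P$ be a graded graph which is not $\nu$-colourable, and suppose that
    every subset of $P$ of size less than $\kappa$ is $\nu$-colourable. Then
    $T(P)$ has $|P|$ vertices and chromatic number $\nu^+$, and all of its
    subgraphs with fewer than $\kappa$ vertices are $\nu$-colourable.
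\end{lem}

\begin{proof}
    We have $|P| \geq \nu^+$, since otherwise $P$ would have an injective
    colouring. Hence $|P \times R| = |P|$. The map $(x,r) \mapsto r$ colours
    $T(P)$ with $\nu^+$ colours, and by lemma~\ref{lem:decisive} no smaller
    number suffices. A subgraph with fewer than $\kappa$ vertices is contained
    in $T(Q)$ for some $Q$ of size less than $\kappa$, and $T(Q)$ is
    $\nu$-colourable by the same lemma.
\end{proof}


\section{Social welfare functions in place of ultrafilters}
\label{sec:welfare}

This section proves the following statement. Theorem~\ref{thm:main} is the case
$\nu = \aleph_0$.

\begin{thm}
    \label{thm:general}
    Let $\nu$ be an infinite cardinal such that $\nu^{\aleph_0} > \nu$, and let
    $\lambda = \beth_\omega(\nu)$. There is a graph with $2^\lambda$ vertices
    and chromatic number $\nu^+$ in which every subgraph with at most $\lambda$
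    vertices is $\nu$-colourable.
\end{thm}

Fix $\nu$ and $\lambda$ as in the theorem. We write $S_n$ for $S_n(\lambda)$ and
$V_n$ for its set of vertices, so that $|V_n| = \lambda$.

\begin{dfn}[profiles and social welfare functions]
    \label{dfn:swf}
    A \emph{profile} on $S_n$ is a function $f : V_n \to \nu$. Two profiles $f$
    and $g$ are \emph{opposed} if $f(u) \neq g(v)$ for every ordered pair
    $(u,v)$ of adjacent vertices. Let $\Omega_n$ be the graph whose vertices are
    the profiles on $S_n$, with opposition as its adjacency relation.

    A \emph{social welfare function} for a set $\F$ of profiles on $S_n$ is a
    map $\sigma : \F \to \nu$ such that $\sigma(f) \neq \sigma(g)$ whenever
    $f,g \in \F$ are opposed.
\end{dfn}

Opposition is symmetric. It is also irreflexive, since a profile opposed to
itself would be a $\nu$-colouring of $S_n$, contrary to part~2 of
lemma~\ref{lem:shift}. Thus $\Omega_n$ is a graph with
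$\nu^\lambda = 2^\lambda$ vertices, and a social welfare function is a
$\nu$-colouring of one of its induced subgraphs. It is an instance of the
exponential graph, which is familiar from work on Hedetniemi's conjecture
\cite{ElZaharSauer1985}.

The voters in this society are the ordered pairs of adjacent vertices. Voter
$(u,v)$ is \emph{settled} under $f$ if $f(u) = f(v)$, and then supports this
common value. As in Fishburn's theorem, an ultrafilter on the voters yields a
social welfare function.%
\footnote{%
Compare \cite[lemma~5.3]{Eastaugh2023}. Ultrafilters are used in a similar way
to study the chromatic number of a product of two graphs; see
Hajnal~\cite{Hajnal1985}.
}

\begin{lem}
    \label{lem:ultrafilter}
    Let $\F$ be a set of profiles on $S_n$, and let $\Uf$ be a
    $\nu^+$-complete ultrafilter on the voters. Suppose that for each
    $f \in \F$, the set of voters settled under $f$ belongs to $\Uf$. Then $\F$
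    has a social welfare function.
\end{lem}

\begin{proof}
    By completeness, for each $f \in \F$ there is a unique value $\sigma(f)$
    whose supporters under $f$ form a member of $\Uf$. If
    $\sigma(f) = \sigma(g)$, then some voter $(u,v)$ supports this value under
    both profiles. Hence $f(u) = g(v)$, and $f$ and $g$ are not opposed.
\end{proof}

We shall only apply this to principal ultrafilters, that is, to dictators. They
are enough to give a possibility theorem for restricted domains.

\begin{lem}
    \label{lem:possibility}
    Every set of at most $\lambda$ profiles on $S_n$ has a social welfare
    function.
\end{lem}

\begin{proof}
    The set is a union of countably many sets of size less than $\lambda$, so it
    suffices to treat a set $\F$ with $|\F| < \lambda$. The map
    $u \mapsto \langle f(u) : f \in \F \rangle$ has at most
    $\nu^{|\F|} < \lambda$ values. By part~2 of lemma~\ref{lem:shift} it takes
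    the same value at two adjacent vertices $u$ and $v$. The voter $(u,v)$ is
    then settled under every $f \in \F$, and we apply
    lemma~\ref{lem:ultrafilter} to the principal ultrafilter at this voter.
\end{proof}

If some $\Omega_n$ is not $\nu$-colourable, it already witnesses the failure of
compactness. The next definition deals with the remaining case.

\begin{dfn}[the graded product]
    \label{dfn:product}
    Let $\Pi = \prod_{n < \omega} V_n$. For $x,y \in \Pi$, put $(x,y) \in E_m$
    if $x(n)$ is adjacent to $y(n)$ in $S_n$ for every $n \leq m$.
\end{dfn}

This is a graded graph with $\lambda^{\aleph_0} = 2^\lambda$ points.

\begin{lem}
    \label{lem:product_small}
    Every $Q \subseteq \Pi$ of size at most $\lambda$ is $\nu$-colourable.
\end{lem}

\begin{proof}
    Partition $Q$ into sets $Q_n$ with $|Q_n| \leq \beth_n(\nu)$. Let $A_n$ be
    the set of ordinals which occur in a tuple $x(n)$ with $x \in Q_n$. Then
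    $|A_n| \leq \beth_n(\nu)$, so $S_n(A_n)$ has a $\nu$-colouring $c_n$ by
    part~1 of lemma~\ref{lem:shift}. For $x \in Q_n$, let $m(x) = n$ and
    $c(x) = c_n(x(n))$. If $x,y \in Q_n$ and $c(x) = c(y)$, then $x(n)$ is not
    adjacent to $y(n)$, and so $(x,y) \notin E_n$.
\end{proof}

Suppose we had ultrafilters as in lemma~\ref{lem:ultrafilter} for all profiles
at once. We could then refute the existence of a colouring of $\Pi$ by taking
limits one coordinate at a time, much as in Rowbottom's proof that measurable
cardinals are Ramsey \cite[\S 7]{Kanamori2003}. The following lemma is the heart
of the paper. It shows that arbitrary social welfare functions can play the part
of these limits.

\begin{lem}
    \label{lem:impossibility}
    Suppose that for every $k < \omega$ there is a social welfare function
    $\sigma_k$ for the set of all profiles on $S_k$. Then $\Pi$ is not
    $\nu$-colourable.
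\end{lem}

\begin{proof}
    Suppose for a contradiction that $(c,m)$ is a $\nu$-colouring of $\Pi$. By a
    \emph{node} of length $k$ we mean an element of $\prod_{n<k} V_n$. Call a
    node $t$ \emph{final} if $t = x \restr (m(x)+1)$ for some $x \in \Pi$, and
    in this case choose such a point $x_t$. Let $U$ be the set of nodes which
    have no final proper initial segment.

    The set $U$ contains the empty node and is closed under initial segments. If
    $t \in U$ has length $k$ and is not final, then $t \concat v \in U$ for
    every $v \in V_k$. Moreover $U$ has no infinite branch, because
    $x \restr (m(x)+2) \notin U$ for every $x \in \Pi$. We may therefore use
    recursion and induction on $U$, proceeding from the extensions of a node to
    the node itself.

    Fix injections $i_0,i_1 : \nu \to \nu$ with disjoint ranges. We define
    $F : U \to \nu$ by recursion. If $t \in U$ is final, let
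    \begin{equation*}
        F(t) = i_0(c(x_t)).
    \end{equation*}
    If $t \in U$ has length $k$ and is not final, let $f_t$ be the profile on
    $S_k$ given by $f_t(v) = F(t \concat v)$, and let
    \begin{equation*}
        F(t) = i_1(\sigma_k(f_t)).
    \end{equation*}

    Say that two nodes $t$ and $t'$ are \emph{parallel} if they have the same
    length $k$, and $t(n)$ is adjacent to $t'(n)$ for every $n < k$. We prove by
    induction on $t \in U$ that $F(t) \neq F(t')$ for every $t' \in U$ which is
    parallel to $t$. Let $k$ be the common length. There are three cases.
    \begin{enumerate}
        \item Exactly one of the nodes is final. Then one of $F(t)$ and $F(t')$
            is in the range of $i_0$, and the other is in the range of $i_1$.
        \item Both nodes are final. Then $m(x_t) = m(x_{t'}) = k-1$, and
            $(x_t,x_{t'}) \in E_{k-1}$ because $t$ and $t'$ are parallel. Hence
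            $c(x_t) \neq c(x_{t'})$.
        \item Neither node is final. Let $u$ and $v$ be adjacent in $S_k$. The
            nodes $t \concat u$ and $t' \concat v$ belong to $U$ and are
            parallel, so $f_t(u) \neq f_{t'}(v)$ by the induction hypothesis for
            $t \concat u$. Thus $f_t$ and $f_{t'}$ are opposed, and
            $\sigma_k(f_t) \neq \sigma_k(f_{t'})$.
    \end{enumerate}
    In each case $F(t) \neq F(t')$, which completes the induction. But the empty
    node is parallel to itself, so $F(\emptyset) \neq F(\emptyset)$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:general}]
    Let $P$ be the disjoint union of $\Pi$ and the graphs $\Omega_n$ for
    $n < \omega$. It is a graded graph of size $2^\lambda$. By
    lemmas~\ref{lem:possibility} and~\ref{lem:product_small}, each of its
    subsets of size at most $\lambda$ is $\nu$-colourable. A $\nu$-colouring of
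    $P$ would give a social welfare function for all of the profiles on each
    $S_n$, together with a $\nu$-colouring of $\Pi$. This is impossible by
    lemma~\ref{lem:impossibility}. Lemma~\ref{lem:transfer}, with
    $\kappa = \lambda^+$, now shows that $T(P)$ is as required.
\end{proof}

The graph $T(P)$ is given explicitly, but the proof does not say which part of
$P$ fails to be colourable. The hypothesis $\nu^{\aleph_0} > \nu$ is used only
to obtain the set $R$ of tests. Under $\GCH$ it holds for $\nu = \aleph_0$ and
fails for $\nu = \aleph_1,\aleph_2,\dotsc$, which accounts for the difference
between theorems~\ref{thm:Shelah} and~\ref{thm:main}.


\section{The Erd\H{o}s--Hajnal problem}
\label{sec:EH}

From now on $\nu = \aleph_0$. Under $\GCH$, theorem~\ref{thm:aleph} is simply a
restatement of theorem~\ref{thm:main}. To weaken the hypothesis we have to deal
with the case where $2^{\aleph_\omega}$ is large. Here we combine
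lemma~\ref{lem:transfer} with a version of Shelah's construction of almost free
families from directed products \cite[chapter~II]{Shelah1994}.

\begin{lem}
    \label{lem:directed}
    Suppose that $\langle \mu_k : k < \omega \rangle$ satisfies the conclusion
    of theorem~\ref{thm:pcf}. Then there is a graded graph on
    $\aleph_{\omega+1}$ which is not $\aleph_0$-colourable, but all of whose
    subsets of size at most $\aleph_\omega$ are.
\end{lem}

\begin{proof}
    For each $\delta < \aleph_{\omega+1}$, fix a partition of $\delta$ into sets
    $D^\delta_n$ with $|D^\delta_n| \leq \aleph_n$. We choose functions
    $f_\beta \in \prod_k \mu_k$ by recursion on $\beta < \aleph_{\omega+1}$. At
    stage $\beta$, for all $\delta$ and $n$ let
    \begin{equation*}
        g^\beta_{\delta,n}(k) = \begin{cases}
            \sup \{ f_\alpha(k) : \alpha \in D^\delta_n \cap \beta \}
                & \text{if } \mu_k > \aleph_n, \\
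            0   & \text{otherwise}.
        \end{cases}
    \end{equation*}
    Each $\mu_k$ is regular, so these functions lie in $\prod_k \mu_k$. There
    are at most $\aleph_{\omega+1}$ of them, and we let $f_\beta$ eventually
    dominate them all. Put $(\alpha,\beta) \in E_m$ if $\alpha \neq \beta$ and
    $f_\alpha(k) = f_\beta(k)$ for some $k \geq m$.

    A set of size at most $\aleph_\omega$ is contained in some
    $\delta < \aleph_{\omega+1}$, so it is enough to colour $\delta$. For
    $\beta \in D^\delta_n$ let $c(\beta) = n$. Choose $m(\beta)$ so that
    $\mu_k > \aleph_n$ and $f_\beta(k) > g^\beta_{\delta,n}(k)$ for all
    $k \geq m(\beta)$. If $\alpha < \beta$ and $c(\alpha) = c(\beta)$, then
    $f_\alpha(k) < f_\beta(k)$ for all $k \geq m(\beta)$, and hence
    $(\alpha,\beta) \notin E_{m(\beta)}$.

    Finally, suppose that $(c,m)$ were an $\aleph_0$-colouring of the whole
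    graded graph. The map
    $\beta \mapsto (c(\beta), m(\beta), f_\beta(m(\beta)))$ has at most
    $\aleph_\omega$ values, so it takes the same value at two ordinals
    $\alpha \neq \beta$. Then $(\alpha,\beta) \in E_{m(\beta)}$, a
    contradiction.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:aleph}]
    Since $\aleph_\omega$ is a strong limit, $\beth_\omega = \aleph_\omega$. If
    $2^{\aleph_\omega} = \aleph_{\omega+1}$, the required graph is given by
    theorem~\ref{thm:main}. Otherwise it is given by theorem~\ref{thm:pcf}
    together with lemmas~\ref{lem:directed} and~\ref{lem:transfer}.
\end{proof}

This result can be restated as an impossibility theorem for a society with
$\aleph_{\omega+1}$ voters and countably many alternatives. The corresponding
statement for $\aleph_2$ voters is due to Todor\v{c}evi\'{c}
\cite{Todorcevic1997}.

\begin{cor}
    \label{cor:impossibility}
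    Suppose that $\aleph_\omega$ is a strong limit. There is no function
    $\sigma : \omega^{\aleph_{\omega+1}} \to \omega$ such that
    $\sigma(x) \neq \sigma(y)$ whenever $x$ and $y$ agree in at most
    $\aleph_\omega$ coordinates.
\end{cor}

\begin{proof}
    Take the graph of theorem~\ref{thm:aleph}, with vertex set
    $\aleph_{\omega+1}$. For each $\beta < \aleph_{\omega+1}$, fix a colouring
    $c_\beta : \beta \to \omega$ of the subgraph induced on $\beta$. Let
    $x_v(\beta) = c_\beta(v)$ if $v < \beta$, and $x_v(\beta) = 0$ otherwise.
    When $u$ and $v$ are adjacent, $x_u$ and $x_v$ differ at every
    $\beta > \max\{u,v\}$. So $v \mapsto \sigma(x_v)$ would be a countable
    colouring of the whole graph.
\end{proof}

We end by proving theorem~\ref{thm:Erdos}. Here no social welfare functions are
needed, since the large cardinal itself rules out a colouring.

\begin{proof}[Proof of theorem~\ref{thm:Erdos}]
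    Let $P$ be the set of strictly increasing functions from $\omega$ to $\eta$.
    Since $\eta$ is inaccessible, $|P| = \eta$. Put $(a,b) \in E_m$ if either
    $b(j) = a(j+1)$ for all $j \leq m$, or $a(j) = b(j+1)$ for all $j \leq m$.
    This makes $P$ a graded graph. By lemma~\ref{lem:transfer}, it suffices to
    show that the subsets of $P$ of size less than $\eta$ are
    $\aleph_0$-colourable and that $P$ is not.

    Let $Q \subseteq P$ have size less than $\eta$. The ordinals occurring in
    its members are bounded by some infinite cardinal $\lambda < \eta$. Take $h$
    as in lemma~\ref{lem:Silver}. For $a \in Q$, let $m(a)$ be the least
    $n \geq 1$ such that
    \begin{equation*}
        h\{a(0),\dotsc,a(n-1)\} \neq h\{a(1),\dotsc,a(n)\},
    \end{equation*}
    and let $c(a)$ be the value on the left. Suppose that $m(a) = m(b) = n$ and
    $(a,b) \in E_n$. By symmetry we may assume that $b(j) = a(j+1)$ for all
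    $j \leq n$. Then $c(b)$ is the value on the right, so $c(a) \neq c(b)$.

    Now suppose that $(c,m)$ were an $\aleph_0$-colouring of $P$. Let
    $H(\emptyset) = \emptyset$, and for $\alpha_0 < \dotsb < \alpha_n < \eta$
    let
    \begin{equation*}
        H\{\alpha_0,\dotsc,\alpha_n\} =
        \{ c(b) : b \in P \wedge m(b) = n \wedge
            (\forall j \leq n)(b(j) = \alpha_j) \}.
    \end{equation*}
    The function $H$ has at most $2^{\aleph_0} < \eta$ values, so some $a \in P$
    has a homogeneous range. Writing $n = m(a)$, we have
    \begin{equation*}
        c(a) \in H\{a(0),\dotsc,a(n)\} = H\{a(1),\dotsc,a(n+1)\}.
    \end{equation*}
    Hence there is $b \in P$ with $c(b) = c(a)$, $m(b) = n$, and
    $b(j) = a(j+1)$ for all $j \leq n$. But then $(a,b) \in E_n$, a
    contradiction.
\end{proof}


\section{Conclusion and further work}
\label{sec:conclusion}

Theorem~\ref{thm:main} moves the provable failure of compactness for countable
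chromatic number beyond the cardinals $\beth_n$ reached by the shift graphs, and
it answers the question of Erd\H{o}s and Hajnal under $\GCH$. The argument rests
on the fact that a social welfare function can substitute for an ultrafilter
even when no ultrafilter is extracted from it.

Three questions remain. The first is whether problem~\ref{prob:EH} has a
positive answer with no assumption on cardinal arithmetic.
Lemma~\ref{lem:directed} covers some cases in which $\aleph_\omega$ is not a
strong limit, but not all of them. The second is whether it is consistent that a
graph is countably chromatic whenever its subgraphs with at most
$2^{\beth_\omega}$ vertices are. By theorem~\ref{thm:Erdos}, a model of this
statement could contain no $\omega$-Erd\H{o}s cardinal. The third is whether
there is a Kirman--Sondermann theorem for the social welfare functions of
\S\ref{sec:welfare}. In particular, one can ask whether a social welfare
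function for all the profiles on a shift graph $S_n$, with $n \geq 1$ and
$\nu = \aleph_0$, must give rise to a nontrivial countably complete and
$\aleph_1$-saturated ideal. Such ideals do not exist below the first weakly
inaccessible cardinal, so a positive answer for shift graphs of arbitrary size
would carry incompactness much further.


\end{document}
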